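# Morphisms onto Fano manifolds of Picard number one have bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex Fano manifold of Picard number one other than projective space. We show that the polynomial degree of a finite surjective morphism $Y\to X$ is bounded linearly in the degree of $Y$, with a constant depending only on the dimension. This proves, in all dimensions, the conjecture that $X$ has no endomorphism of degree greater than one. It also proves the boundedness conjecture of Amerik and Van de Ven for morphisms between projective manifolds with $b_2=1$.

## 1. Introduction

We work over $\mathbb C$, and varieties are irreducible. Every projective $n$-fold has finite morphisms of arbitrarily large degree onto $\mathbb P^n$. Two conjectures say that such behaviour is special to projective space.

**Endomorphism conjecture** (1980s; see [HN11]). A Fano manifold of Picard number one with a surjective endomorphism of degree greater than one is a projective space.

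**Boundedness conjecture** ([Am97, Conjecture B], suggested by Van de Ven). Let $X$ and $Y$ be smooth projective varieties of dimension $n\ge2$ with $b_2=1$, and assume $X\not\cong\mathbb P^n$. Then the degree of a finite morphism $Y\to X$ is bounded in terms of discrete invariants of $X$ and $Y$.

### Previous results

Boundedness is known for threefolds [ARV99] and for quadric targets [Sc96, Am06]. Sheppard [Sh03] used the Chern number inequality of [ARV99] to bound the polynomial degree of morphisms between hypersurfaces, and determined it when the target is of general type. Further classes of Fano targets are treated in [HM03, SZ22, KT25].

The endomorphism conjecture is known in the following cases:

- homogeneous spaces and hypersurfaces [PS89, Be01];
- manifolds containing a rational curve with trivial normal bundle [HM03];
- almost homogeneous manifolds, and those with linear varieties of minimal rational tangents [HN11];
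- certain manifolds of large index or with big tangent bundle [SZ22, SZ23];
- manifolds that fail Bott vanishing [KT25], which settles all currently known Fano fourfolds of Picard number one [F26];
- Galois endomorphisms [JL26].

To our knowledge, both conjectures were open in every dimension $n\geq4$.

### New results

**Theorem A.** *For every $n$ there is a constant $c(n)$ with the following property. Let $X\not\cong\mathbb P^n$ be a Fano $n$-fold of Picard number one. Let $Y$ be a smooth projective $n$-fold with a very ample divisor $L$, and let $f:Y\to X$ be a finite morphism. If $f^*(-K_X)-mL$ is nef, then*
$$m\le c(n)\,L^n .$$
*In particular, if $Y$ has Picard number one, then $\deg f\le c(n)^n\,(L^n)^{n+1}$.*

The exponents of $L^n$ are optimal for $n\ge3$. Raising the coordinates to the power $a$ maps the Fermat hypersurface of degree $2a$ onto the quadric, with $m=na$ and $\deg f=a^{n+1}$. We do not compute $c(n)$.

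**Corollary B.** *The endomorphism conjecture holds in every dimension.*

**Corollary C.** *The boundedness conjecture holds in every dimension.*

The first step of the proof needs no assumption on the Picard number. Recall that a surjective endomorphism $g$ is *int-amplified* if $g^*L-L$ is ample for some ample $L$.

**Theorem D.** *Let $X$ be a smooth uniruled projective variety. Suppose that $X$ is the image, under a finite morphism, of a smooth projective variety with an int-amplified endomorphism. Then for every minimal covering family of rational curves on $X$, the variety of minimal rational tangents at a general point is a union of linear subspaces.*

### Method

A complete one-parameter family of minimal rational curves through a general point sweeps out a cone. In §3 we apply Kawamata–Viehweg vanishing to the preimage of this cone in $Y$. When $m$ is large, one-forms along the preimage of one ruling extend over the preimage of the whole cone. Taking the trace on a second ruling shows that the variety of minimal rational tangents is linear.

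In the linear case, $X$ carries a multivalued fibration with a branch divisor $E$. A height argument in §4 shows that almost all sheets of $f$ are highly ramified along $E$. If $m/L^n$ were unbounded, $(X,E)$ would therefore be log canonical with $-(K_X+E)$ nef. In §5 we show that this is incompatible with the monodromy of the fibration.

Several ingredients have precedents. Pulled-back conormal sections of rational curves, and branch divisors of multivalued fibrations, appear in [HM01, HM03, HN11]. Traces of differential forms are central to [KT25]. Lemma 2.3 is in the spirit of [BH14]. Lemma 5.1 adapts the pseudomanifold property of dual complexes [KK10, KX16].

## 2. Covers with small source

Let $X$ be a smooth projective $n$-fold and $H$ an ample divisor on $X$.

**Definition.** For $\varepsilon>0$, an *$\varepsilon$-cover* of $(X,H)$ is a finite surjective morphism $f:Y\to X$ from a smooth projective variety, together with a divisor $M$ on $Y$, such that:

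1. $\mathcal O_Y(M)$, $\mathcal O_Y(M+K_Y)$, $\mathcal O_Y(M-K_Y)$ and $T_Y(M)$ are globally generated;
2. $\varepsilon f^*H-M$ is nef.

We always write $d=\deg f$.

**Lemma 2.1.** *Let $f:Y\to X$ be finite and surjective with $Y$ smooth. Let $L$ be very ample on $Y$, and put $\delta=L^n$. If $f^*H-mL$ is nef and $m>0$, then $M=(\delta+n)L$ makes $f$ an $\varepsilon$-cover with $\varepsilon=(\delta+n)/m$.*

*Proof.* The bundle $\Omega_Y^j((j+1)L)$ is globally generated, as a quotient of the corresponding bundle on projective space. The divisor $(\delta-n-2)L-K_Y$ is base point free [BM93]. Indeed, it is the class of the conductor of a general projection of $Y$ to a hypersurface in $\mathbb P^{n+1}$, and this conductor can be chosen to miss any given point. Since $T_Y=\Omega_Y^{n-1}(-K_Y)$, condition 1 follows. Condition 2 is immediate. ∎

**Lemma 2.2.** *For an $\varepsilon$-cover there are integers $a,b$ such that every morphism $w:T\to Y$ gives an exact sequence, functorial in $T$,*
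$$0\to w^*\Omega_Y\to \mathcal O_T(w^*M)^{\oplus a}\to\mathcal O_T((n+2)w^*M)^{\oplus b}.$$

*Proof.* Let $\mathcal N$ be the kernel of a surjection $\mathcal O_Y^{\oplus a}\to T_Y(M)$ with $a>n$. Then $\mathcal N^\vee$ is globally generated, with determinant $nM-K_Y$. Hence $\mathcal N(nM-K_Y)=\bigwedge^{a-n-1}\mathcal N^\vee$ is globally generated. Adding $M+K_Y$ shows that $\mathcal N((n+1)M)$ is globally generated. We obtain a presentation
$$\mathcal O_Y(-(n+2)M)^{\oplus b}\to\mathcal O_Y(-M)^{\oplus a}\to T_Y\to0 .$$
Pull it back and dualize. ∎

**Lemma 2.3.** *Let $R$ be the ramification divisor of an $\varepsilon$-cover, and put $\Delta_f=\frac1d f_*R$. Then $(X,\Delta_f)$ is klt, and*
$$(K_X+\Delta_f)\cdot H^{n-1}\le\varepsilon H^n.$$

*Proof.* The left side equals $\frac1d K_Y\cdot(f^*H)^{n-1}$, and $\varepsilon f^*H-K_Y$ is nef. This gives the inequality.

Let $D$ be a prime divisor over $X$. Let $D_i$ be the divisors over $Y$ lying above it, with ramification indices $r_i$ and residue degrees $s_i$, so that $\sum r_is_i=d$. Write $A_X$ and $A_Y$ for log discrepancies. The ramification formula [KM98, proof of 5.20] gives
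$$A_Y(D_i)+\operatorname{ord}_{D_i}R=r_iA_X(D).$$
We have $A_Y(D_i)>0$ because $Y$ is smooth. Since $f_*R$ is the norm of $R$,
$$\operatorname{ord}_D f_*R=\sum s_i\operatorname{ord}_{D_i}R<d\,A_X(D).$$
Thus $(X,\Delta_f)$ is klt. ∎

## 3. Linearity of minimal rational tangents

Assume that $X$ is uniruled. A *minimal covering family* is a component $\mathcal K$ of the normalized space of rational curves whose members dominate $X$, and whose members through a general point $x$ form a proper family. Such families exist. Let $\mathcal K_x$ be the normalization of the subfamily through $x$. Put $p=-K_X\cdot C-2$, where $C$ is a member of $\mathcal K$.

We use the following facts for general $x$. The first two are collected in [Ar06, §2].

**(R1)** $\mathcal K_x$ is smooth and projective of pure dimension $p$. It carries a $\mathbb P^1$-bundle mapping to $X$, with a section contracted to $x$. All its members are free. A general member $\gamma:\mathbb P^1\to X$ of each component satisfies
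$$\gamma^*T_X\cong\mathcal O(2)\oplus\mathcal O(1)^{p}\oplus\mathcal O^{n-1-p}.$$

**(R2)** [Ke02, HM04] Every member is immersed at $x$. The map $\tau:\mathcal K_x\to\mathbb P(T_xX)$ sending a curve to its tangent line is a finite morphism, birational onto its image $\mathcal C_x$. This image is the *variety of minimal rational tangents*.

**(R3)** [Ar06, Theorem 3.1] Suppose that $\mathcal C_x$ is a union of linear subspaces. Then there are a dominant generically finite morphism $V\to X$ and a $\mathbb P^{p+1}$-bundle $V\to B$ such that general members of $\mathcal K$ lift to lines in the fibres.

**Theorem 3.1.** *Suppose that for general $x$ the variety $\mathcal C_x$ has an irreducible component of degree $e\ge2$. Put $\lambda=H\cdot C$. Then every $\varepsilon$-cover of $(X,H)$ satisfies*
$$\varepsilon\ge\frac1{(n+2)e\lambda}.$$

*Proof.* Suppose that $f:Y\to X$ is an $\varepsilon$-cover with $(n+2)\varepsilon<1/(e\lambda)$.

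**Step 1: a cone.** For a general member $\gamma$ of $\mathcal K$, the curve $\mathbb P^1\times_XY$ is smooth. Indeed, the evaluation map of the family of free curves is smooth [Ko96, II.3.5]. Its base change to $Y$ therefore has smooth total space, and generic smoothness applies.

Choose $x$ general, in particular outside the branch locus of $f$. Let $Z$ be a component of $\mathcal K_x$ whose image has degree $e$. Note that $1\le p\le n-2$. Choose a general pair $\gamma_0,\gamma_1\in Z$, with $\gamma_i(0)=x$.

By (R1), the covectors $\xi(0)$, for $\xi\in H^0(\mathbb P^1,\gamma_0^*\Omega_X)$, cut out a $p$-plane in $\mathbb P(T_xX)$. This plane does not contain the nonlinear $p$-fold $\tau(Z)$. So we can fix $\xi$ such that
$$\langle\xi(0),\gamma_1'(0)\rangle\ne0. \tag{3.1}$$

Let $\Lambda\subset\mathbb P(T_xX)$ be a general linear subspace of codimension $p-1$ through $\tau(\gamma_0)$ and $\tau(\gamma_1)$. As the pair varies, these subspaces dominate the Grassmannian. By Bertini's theorem, $\Gamma=Z\cap\tau^{-1}(\Lambda)$ is a smooth irreducible projective curve.

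Let $S\to\Gamma$ be the ruled surface given by (R1). Denote by $u:S\to X$ the evaluation map, by $\Sigma$ the contracted section, and by $F_0,F_1$ the fibres corresponding to $\gamma_0,\gamma_1$. By (R2), the normal bundle of $\Sigma$ is $\tau^*\mathcal O(-1)|_\Gamma$, so $\Sigma^2=-e$. Since $u^*H\cdot\Sigma=0$ and $u^*H\cdot F_0=\lambda$, we get
$$F_0+\tfrac1e\Sigma\equiv\tfrac1{e\lambda}\,u^*H. \tag{3.2}$$
This class is nef and big.

**Step 2: extending sections.** The scheme $S\times_XY$ is finite and flat over $S$, and it is étale over a neighbourhood of $\Sigma$. The preimages $F_0',F_1'$ of $F_0,F_1$ are smooth Cartier divisors, so $S\times_XY$ is also smooth along them. Let $T$ be a resolution that is an isomorphism over the smooth locus, and let $w:T\to Y$ be the induced map. The surface $T$ may be disconnected, but each of its components dominates $S$.

The preimage $\Sigma'$ of $\Sigma$ is a disjoint union of $d$ curves $\Sigma_y$, indexed by $y\in f^{-1}(x)$, with $w(\Sigma_y)=y$. Each $\Sigma_y$ meets each of $F_0'$ and $F_1'$ transversally in one point. Put $D=F_0'+\Sigma'$.

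For $j\in\{1,n+2\}$, equation (3.2) gives
$$Q_j:=F_0'+\tfrac1e\Sigma'-j\,w^*M\equiv\Big(\tfrac1{e\lambda}-j\varepsilon\Big)w^*f^*H+j\,w^*(\varepsilon f^*H-M).$$
Thus $Q_j$ is nef and big on every component of $T$. Its fractional part has smooth support, and $\lceil Q_j\rceil=D-jw^*M$. Kawamata–Viehweg vanishing gives
$$H^i(T,\mathcal O_T(jw^*M-D))=0\qquad(i=0,1).$$
So restriction to $D$ is bijective on global sections of $\mathcal O_T(jw^*M)$, for both values of $j$. Applying Lemma 2.2 to $T$ and to $D$, we conclude that
$$H^0(T,w^*\Omega_Y)\xrightarrow{\ \sim\ }H^0(D,w^*\Omega_Y|_D). \tag{3.3}$$

**Step 3: the trace.** The map $df^*:f^*\Omega_X\to\Omega_Y$ turns $\xi$ into a section of $w^*\Omega_Y$ on $F_0'$. On $\Sigma_y$ this bundle is trivial with fibre $T_y^*Y$, and we take the constant section $df_y^*\xi(0)$. These sections agree at the nodes of $D$, so they glue. By (3.3) they extend to a section $\alpha\in H^0(T,w^*\Omega_Y)$.

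Let $\beta$ be the image of $\alpha|_{F_1'}$ under $w^*\Omega_Y|_{F_1'}\to\Omega_{F_1'}$. It is a holomorphic one-form, so its trace to $F_1\cong\mathbb P^1$ is zero.

On the other hand, $F_1'\to F_1$ is étale over $0$, and the points above $0$ are the points $F_1'\cap\Sigma_y$. At such a point $\alpha$ has the value $df_y^*\xi(0)$. The value of the trace at $0$ is therefore
$$\sum_{y\in f^{-1}(x)}\big\langle df_y^*\xi(0),\,df_y^{-1}\gamma_1'(0)\big\rangle=d\,\langle\xi(0),\gamma_1'(0)\rangle .$$
This contradicts (3.1). ∎

*Proof of Theorem D.* Let $f:Y\to X$ be finite and surjective, and let $g$ be an int-amplified endomorphism of $Y$. Choose a very ample $L$ and numbers $q>1$, $a>0$ such that $g^*L-qL$ and $f^*H-aL$ are nef. Then $(f\circ g^i)^*H-aq^iL$ is nef for all $i$. By Lemma 2.1, $X$ has $\varepsilon$-covers for arbitrarily small $\varepsilon$. Now apply Theorem 3.1. ∎

## 4. Ramification in the linear case

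In this section $X\not\cong\mathbb P^n$ is Fano of Picard number one, and $\mathcal C_x$ is a union of linear subspaces for general $x$. This includes the case $p=0$. Recall that $X$ is simply connected.

### 4.1. The branch divisor

Take $\mu:V\to X$ and the $\mathbb P^k$-bundle $\pi:V\to B$ from (R3), where $k=p+1$. We may assume that $B$ is smooth. Both $K_V$ and $\mu^*K_X$ have degree $-(k+1)$ on lines in the fibres, so the ramification divisor of $\mu$ does not dominate $B$. After shrinking $B$, we may assume that **$\mu$ is étale**. We have $k<n$, since otherwise $\mathbb P^n\to X$ would be an étale cover.

Every nonzero effective divisor on $X$ is ample. Hence its pullback to $V$ meets every fibre of $\pi$.

We fix the following notation.

- $K$ is the Galois closure of $\mathbb C(V)$ over $\mathbb C(X)$, with Galois group $G$ of order $N$.
- $\Phi$ is the algebraic closure of $\mathbb C(B)$ in $K$, and $G_\Phi=\{\sigma\in G:\sigma\Phi=\Phi\}$.
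- $X'$ is the normalization of $X$ in the fixed field $K^{G_\Phi}$.
- $E\subset X$ is the reduced branch divisor of $X'\to X$.

Since $G_\Phi$ contains $\operatorname{Gal}(K/\mathbb C(V))$, we have $\mathbb C(X')\subset\mathbb C(V)$.

**Lemma 4.1.** *The divisor $E$ is nonzero. Each component $E_0$ of $E$ has the following properties.*

1. *The preimage of $E_0$ in $X'$ is reducible.*
2. *There are an extension $v$ of $\operatorname{ord}_{E_0}$ to $K$ and an element $\sigma$ of its inertia group such that $\sigma\Phi\ne\Phi$ and $v|_\Phi$ is nontrivial.*

*Proof.* Suppose that $G_\Phi=G$. Then $\Phi^G\subset\mathbb C(X)$ has transcendence degree $n-k>0$, so it contains a nonconstant function $g$. We have $\mu^*g\in\mathbb C(B)$, because $\mathbb C(B)$ is algebraically closed in $\mathbb C(V)$. Since $\mu$ is étale, the polar divisor of $\mu^*g$ is the pullback of the polar divisor of $g$. It misses a general fibre of $\pi$, which is impossible.

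So $X'\to X$ has degree greater than one. Purity of the branch locus and simple connectedness give $E\ne0$.

A component of the nonzero divisor $\mu^*E_0$ determines a divisor of $X'$ that is unramified over $E_0$. By the definition of $E$, another divisor of $X'$ is ramified over $E_0$. This proves (1).

Choose $v$ above such a ramified divisor. Its inertia group is not contained in $G_\Phi$, which provides $\sigma$. If $v$ were trivial on $\Phi$, it would have a centre on $V$, because $\pi$ is proper. Then $v|_{\mathbb C(V)}$ would be unramified over $\mathbb C(X)$, contrary to its choice. ∎

### 4.2. Few sheets have small ramification index

Fix a component $E_0$ of $E$. For an $\varepsilon$-cover $f:Y\to X$ and an integer $r\ge1$, put
$$d_r=\sum_{E'}r\,[\mathbb C(E'):\mathbb C(E_0)],$$
where $E'$ runs over the components of $f^{-1}(E_0)$ with ramification index $r$. Thus $\sum_rd_r=d$.

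**Proposition 4.2.** *For every $r$ there is a constant $C_r$, independent of $\varepsilon$ and of the cover, such that $d_r\le C_r\,\varepsilon\, d$.*

The idea is as follows. The Taylor coefficients on $Y$ of functions in $\Phi$ have small degree along the fibres of $\pi$. This persists when the fibres degenerate to the divisor defined by $v$. The same holds for $\sigma\Phi$, and the two fibrations agree on that divisor. But the two fields together generate a function that is nonconstant on the common degenerate fibres, and its degree there is not small.

*Proof.* Take $v$ and $\sigma$ from Lemma 4.1. Extend $v$ to an algebraic closure $K^a$ of $K$. Extend $\sigma$ to an element of the inertia group of $v$ in $\operatorname{Gal}(K^a/\mathbb C(X))$. Let $\kappa$ be the residue field of $K^a$, and write $\bar g\in\kappa$ for the residue of an element $g$ with $v(g)\ge0$.

**Step 1: two heights.** By Abhyankar's inequality, the restriction of a divisorial valuation to a subfield containing $\mathbb C$ is trivial or divisorial. So we can choose smooth projective models $W$ of $K$ and $B^*$ of $\Phi$ with these properties:

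- the maps $W\to X$ and $W\to B^*$ are morphisms;
- the centres of $v$ are divisors $D\subset W$ and $D^*\subset B^*$;
- the generic fibre $F$ of $W\to B^*$ maps to $V$ by a morphism.

Let $F_0$ be the generic fibre of $D\to D^*$. We may assume that $D$ is smooth. Then $F$ and $F_0$ are smooth projective of dimension $k$, over $\Phi$ and $\mathbb C(D^*)$ respectively.

An ample divisor $A$ on $W$ defines function field heights $h$ on $K^a$ and $h_0$ on $\kappa$ [BG06, Chapter 1]. Explicitly, for $g$ in a finite extension $K'$ of $K$, let $F'$ be the normalization of $F$ in $K'$. Then $h(g)$ is the $A$-degree of the polar divisor of $g$ on $F'$, divided by $[K':K]$. The height $h_0$ is defined in the same way from $F_0$.

Each height vanishes exactly on the elements algebraic over its ground field. Each satisfies
$$h(g+g')\le h(g)+h(g'),\qquad h(gg')\le h(g)+h(g'),\qquad h(g^j)=|j|\,h(g). \tag{4.1}$$

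We claim that every finite family $(g_\alpha)$ in $K^a$ with $\prod_\alpha(T-g_\alpha)\in K[T]$ satisfies
$$\sum_{v(g_\alpha)\ge0}h_0(\bar g_\alpha)\le\sum_\alpha h(g_\alpha). \tag{4.2}$$

Scale the polynomial so that its coefficients $a_i$ satisfy $\min v(a_i)=0$. Its reduction is a nonzero scalar multiple of $\prod_{v(g_\alpha)\ge0}(T-\bar g_\alpha)$. By Gauss's lemma, the two sides of (4.2) are the projective heights of $(\bar a_i)$ and of $(a_i)$.

Consider the regular scheme $\mathcal W=W\times_{B^*}\operatorname{Spec}\mathcal O_{B^*,D^*}$. It is flat and projective over a discrete valuation ring. On $\mathcal W$, regard the $a_i$ as sections of a line bundle $\mathcal M$ with no common divisorial zero. The height of $(a_i)$ is $\mathcal M\cdot A^{k-1}\cdot F$. By flatness, this equals the corresponding intersection number on the special fibre.

Every component of the special fibre contributes nonnegatively, since $\mathcal M$ has a nonzero section on it. The component $F_0$ contributes at least the height of $(\bar a_i)$. This proves (4.2).

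**Step 2: a function of positive height.** The fields $\Phi$ and $\sigma\Phi$ are distinct, algebraically closed in $K$, and of transcendence degree $n-k$. Their compositum therefore has transcendence degree at least $n-k+1$. The restriction of $v$ to the compositum is divisorial, so its residue field has transcendence degree at least $n-k$.

Since $\dim D^*=n-k-1$, there is an element $\varphi\in\Phi\cdot\sigma\Phi$ with $v(\varphi)=0$ whose residue is transcendental over $\mathbb C(D^*)$. As $\bar\varphi\in\mathbb C(D)$, its height is an integer, so
$$h_0(\bar\varphi)\ge1. \tag{4.3}$$

Choose generators $g_1,\dots,g_a$ of the field $\Phi$ with $v(g_i)\ge0$. Write $\varphi=P/Q$, where $P$ and $Q$ are polynomials over $\mathbb C$ in the $g_i$ and the $\sigma g_i$. Also fix a nonzero $z\in\Phi$ with $v(z)>0$.

None of these choices depends on the cover. Below, $C$ denotes constants that depend only on these choices and on $r$.

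**Step 3: derivatives have small height.** Let $f:Y\to X$ be an $\varepsilon$-cover. Divide a general section of $T_Y(M)$ by a general section of $\mathcal O_Y(M)$, whose zero divisor we call $Z$. This gives a rational vector field $\partial$ on $Y$. At the generic point of every component of $f^{-1}(E_0)$, it is regular and transverse to that component.

Let $I$ be the set of the $d$ embeddings $\iota:\mathbb C(Y)\to K^a$ over $\mathbb C(X)$. Through each $\iota$, the derivation $\partial$ extends uniquely to a derivation $\partial_\iota$ of $K^a$. For $\gamma\in\operatorname{Gal}(K^a/\mathbb C(X))$ we have $\partial_{\gamma\iota}=\gamma\partial_\iota\gamma^{-1}$.

Put $c_0=H\cdot A^{k-1}\cdot F$. We claim that for every $g\in K^a$ algebraic over $\Phi$,
$$h(\partial_\iota^{\,j}g)\le2jc_0\,\varepsilon. \tag{4.4}$$

Choose an étale morphism $B'\to B$ with $\mathbb C(B')=\mathbb C(B)(g)$ and with $g$ regular on $B'$. The scheme $V'=B'\times_BV\times_XY$ is étale over $Y$, and $g$ is regular on it. Each application of $\partial$ raises the order of poles by at most $2Z$. So $\partial^jg$ has poles bounded by $2jZ$ on $V'$.

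Let $K'/K$ be a finite extension containing $g$ and $\iota\mathbb C(Y)$, and let $F'$ be the normalization of $F$ in $K'$. Then $F'$ maps to $V$. It maps to $Y$ because $f$ is finite and $F'$ is normal. It maps to $B'$ because elements algebraic over $\Phi$ are regular on $F'$. Hence $F'$ maps to $V'$, and the poles of $\partial_\iota^jg$ on $F'$ are bounded by the pullback of $2jZ$. Since $\varepsilon f^*H-Z$ is nef, (4.4) follows.

**Step 4: Puiseux expansions.** For each $\iota$, the valuation $v\circ\iota$ is centred on a component $E'$ of $f^{-1}(E_0)$. Let $r_\iota$ be the ramification index of $E'$. The set $I_r=\{\iota:r_\iota=r\}$ has exactly $d_r$ elements.

By transversality, the completion of $\mathbb C(Y)$ along $E'$ can be written as $\mathbb C(E')((s))$, with $\partial=d/ds$. Passing to algebraic closures gives an embedding
$$\mathcal P_\iota:K^a\longrightarrow\bigcup_{j\geq1}\kappa((s^{1/j}))$$
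with three properties:

- $v$ becomes $r_\iota^{-1}\operatorname{ord}_s$;
- the residue becomes the constant term;
- $\partial_\iota$ becomes $d/ds$.

Since $K/\mathbb C(X)$ is Galois of degree $N$, the image of $K$ lies in $\kappa((u))$, where $u=s^{1/N}$.

Define the integers
$$\ell=Nr\,v(z),\qquad J=Nr\,v(Q),$$
and fix an $\ell$-th root $t\in K^a$ of $z$. Since $v(t)>0$, the expansion of $t$ is nonconstant, so $\partial_\iota t\ne0$ for all $\iota\in I$. Put $\nabla_\iota=(\partial_\iota t)^{-1}\partial_\iota$, and consider the elements
$$\nabla_\iota^{\,j}g_i,\qquad\nabla_\iota^{\,j}\big(1/\partial_\iota t\big)\qquad(1\le i\le a,\ \ 0\le j\le J+N). \tag{4.5}$$
These are fixed rational expressions in the $g_i$, in $t$, and in their $\partial_\iota$-derivatives. By (4.1) and (4.4), each has height at most $C\varepsilon$. The same holds for every other choice of the root $t$.

For $\iota\in I_r$, the element $t$ is a uniformizer of $\kappa[[u]]$, and $\nabla_\iota=d/dt$. Also $1/\partial_\iota t=ds/dt$. Hence the elements (4.5) have nonnegative valuation. Up to factorials, their residues are the Taylor coefficients of $g_i$ and of $ds/dt$ in the variable $t$. Let $\eta(\iota)$ be the sum of the heights $h_0$ of these residues.

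Fix one expression in (4.5). Let $\iota$ run over all of $I$, and let $t$ run over all $\ell$-th roots of $z$. The resulting family of $\ell d$ elements is permuted by $\operatorname{Gal}(K^a/K)$, so (4.2) applies to it. Summing over the expressions and discarding nonnegative terms, we obtain
$$\sum_{\iota\in I_r}\eta(\iota)\le C\varepsilon d. \tag{4.6}$$

**Step 5: comparing the two fibrations.** Let $\iota\in I_r$, and write $s=\sum_{j\ge N}s_jt^j$ with $s_N\ne0$. For a suitable choice of root,
$$u=s_N^{1/N}\,t\,\Big(1+\sum_{j\ge1}\frac{s_{N+j}}{s_N}t^j\Big)^{1/N}.$$
Invert this series and substitute it into the $t$-expansion of $g_i$. The coefficients of $1,u,\dots,u^J$ in $\mathcal P_\iota(g_i)$ are then universal polynomials in $s_N^{\pm1/N}$ and the residues of the elements (4.5). By (4.1), their heights are at most $C\eta(\iota)$. This uses only the three listed properties of $\mathcal P_\iota$.

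The automorphism $\sigma$ preserves $v$ and acts trivially on $\kappa$. Hence $\sigma^{-1}\iota\in I_r$, and $\mathcal P_\iota\circ\sigma$ has the three properties for the index $\sigma^{-1}\iota$. It follows that the coefficients of $1,u,\dots,u^J$ in $\mathcal P_\iota(\sigma g_i)$ have heights at most $C\eta(\sigma^{-1}\iota)$.

Both $\mathcal P_\iota(P)$ and $\mathcal P_\iota(Q)$ have order $J$ in $u$, and $\bar\varphi$ is the ratio of their leading coefficients. By (4.1) and (4.3),
$$1\le h_0(\bar\varphi)\le C\big(\eta(\iota)+\eta(\sigma^{-1}\iota)\big).$$
Summing over $\iota\in I_r$ and using (4.6) gives $d_r\le C\varepsilon d$. ∎

**Remark 4.3.** Apart from $c_0$ and $\ell$, the constants in this proof only count applications of (4.1). So $C_r$ depends only on $r$, $N$, $a$, $v(z)$, $v(Q)$, $c_0$, and the degrees of the polynomials $P$ and $Q$.

**Corollary 4.4.** *For every $\theta>0$ there is an $\varepsilon_1>0$ such that every $\varepsilon$-cover with $\varepsilon<\varepsilon_1$ satisfies $\Delta_f\ge(1-\theta)E$.*

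*Proof.* The coefficient of $E_0$ in $\Delta_f$ is $1-\frac1d\sum_r d_r/r$. For every $r_0$, this is at least
$$1-\frac1{r_0}-\varepsilon\sum_{r<r_0}C_r.$$
Choose $r_0>2/\theta$. Then choose $\varepsilon_1$ small enough for each of the finitely many components $E_0$. ∎

## 5. Covers of log Calabi–Yau pairs

We use the following standard results on log canonical (lc) pairs with effective boundary.

**(P1)** An lc pair has a crepant projective dlt modification in which every exceptional divisor has coefficient one [KK10, Theorem 3.1].

**(P2)** An intersection of lc centres is a union of lc centres [Ko13, Chapter 4].

**(P3)** Let $(U,\Theta)$ be dlt. Its lc centres are the strata of $\lfloor\Theta\rfloor$. At their generic points, $U$ is smooth and $\Theta$ is a reduced simple normal crossing divisor. Each component $D$ of $\lfloor\Theta\rfloor$ is normal. Adjunction gives a dlt pair $(D,\Theta_D)$ whose lc centres are those of $(U,\Theta)$ properly contained in $D$ [Ko13, §4.2].

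**(P4)** Let $(U,\Theta)$ be projective and lc, with $K_U+\Theta\sim_{\mathbb Q}0$. If the non-klt locus is disconnected, then the pair is plt and has exactly two lc centres [KK10, Proposition 5.1].

**Lemma 5.1.** *Let $(U,\Theta)$ be a projective dlt pair with $K_U+\Theta\sim_{\mathbb Q}0$. Let $\nu:\tilde U\to U$ be a finite Galois morphism from a normal variety. Assume that the divisor $\tilde\Theta$ defined by*
$$K_{\tilde U}+\tilde\Theta=\nu^*(K_U+\Theta)$$
*is effective. If an element $\sigma$ of the Galois group maps one minimal lc centre of $(\tilde U,\tilde\Theta)$ to itself, then it maps every lc centre to itself.*

*Proof.* By the ramification formula for discrepancies, $(\tilde U,\tilde\Theta)$ is lc. Its lc centres are the irreducible components of the preimages of the lc centres of $(U,\Theta)$. In particular, its non-klt locus is $\lfloor\tilde\Theta\rfloor$.

We argue by induction on $\dim U$. Call a subvariety *stable* if $\sigma$ maps it to itself.

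*Claim.* If a component $\tilde D$ of $\lfloor\tilde\Theta\rfloor$ contains a stable minimal lc centre $\tilde Z$, then every lc centre contained in $\tilde D$ is stable.

Since $\tilde\Theta\ge0$, the cover is unramified in codimension one outside $\operatorname{Supp}\Theta$. By (P3) and purity, its analytic germ at a general point of $\tilde Z$ is branched only along coordinate hyperplanes. This germ is therefore a quotient, by a finite diagonal group, of a cover that extracts roots of coordinates.

Put $D=\nu(\tilde D)$. The local description shows that $\nu^{-1}(D)$, with its reduced structure, is irreducible and normal near a general point of $\tilde Z$. Both $\tilde D$ and $\sigma\tilde D$ contain $\tilde Z$, so they are equal. If $\tilde Z=\tilde D$, the claim is proved. This covers the case $\dim U=1$.

Otherwise, let $\hat D$ be the normalization of $\tilde D$. The morphism $\hat D\to D$ is Galois, and $\sigma$ induces an element of its group. Adjunction commutes with finite pullback. So the crepant pullback of $\Theta_D$ is the different of $(\tilde U,\tilde\Theta)$ on $\hat D$, which is effective [Ko13, §4.1].

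Since $\tilde D$ is normal at the generic point of $\tilde Z$, exactly one subvariety of $\hat D$ maps onto $\tilde Z$. It is a stable minimal lc centre. By induction, all lc centres on $\hat D$ are stable. Their images are all the lc centres properly contained in $\tilde D$. This proves the claim.

By hypothesis, the claim applies to some component $\tilde D$. If another component meets $\tilde D$, then by (P2) the intersection contains a minimal lc centre. That centre is stable, so the claim applies to the second component as well. This proves the lemma when $\lfloor\tilde\Theta\rfloor$ is connected.

If $\lfloor\tilde\Theta\rfloor$ is disconnected, then by (P4) there are exactly two lc centres. One is stable, so the other is too. ∎

**Proposition 5.2.** *Let $X$ be a smooth simply connected projective variety. Let $E$ be a reduced divisor such that $(X,E)$ is lc and $-(K_X+E)$ is semiample. Let $X'\to X$ be a finite surjective morphism from a normal variety, étale over $X\setminus E$. Then every component of $E$ has irreducible preimage in $X'$.*

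*Proof.* Passing to the Galois closure, we may assume that the cover is Galois, with group $G'$. By purity and simple connectedness, $G'$ is generated by the inertia groups of the prime divisors of $X'$ over $E$.

By Bertini's theorem, there is an effective $\Delta\sim_{\mathbb Q}-(K_X+E)$ such that $(X,E+\Delta)$ is lc. Let $(U,\Theta)$ be a dlt modification as in (P1), and let $\tilde U$ be the normalization of $U$ in $\mathbb C(X')$. Every branch divisor of $\tilde U\to U$ is either exceptional over $X$ or the strict transform of a component of $E$. So it has coefficient one in $\Theta$. It follows that $\tilde\Theta\ge0$.

Let $\tilde E\subset\tilde U$ be a prime divisor dominating a component of $E$. It is an lc centre. An element of its inertia group fixes it pointwise, and hence fixes a minimal lc centre. By Lemma 5.1, that element maps every lc centre to itself.

Such elements generate $G'$, so $G'$ maps every lc centre to itself. But $G'$ acts transitively on the divisors above each component of $E$. So there is only one such divisor for each component. ∎

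## 6. Proofs of the main results

### Proof of Theorem A

Take $H=-K_X$. We will find $\varepsilon_0>0$, depending only on $n$, such that every $\varepsilon$-cover of $X$ has $\varepsilon\ge\varepsilon_0$. Lemma 2.1 then gives
$$m\le\frac{L^n+n}{\varepsilon_0}\le\frac{n+1}{\varepsilon_0}\,L^n .$$
If $Y$ has Picard number one, write $f^*H\equiv mL$. The degree bound then follows from $\deg f\cdot H^n=m^nL^n$.

**A fixed target.** Choose a minimal covering family on $X$. If $\mathcal C_x$ is not a union of linear subspaces for general $x$, then Theorem 3.1 provides $\varepsilon_0$.

Otherwise, let $E$ be the divisor of §4.1. By Lemma 4.1(1), the conclusion of Proposition 5.2 fails for $X'\to X$. Since $\operatorname{Pic}X=\mathbb Z$, either $(X,E)$ is not lc or $K_X+E$ is ample. So there is a rational $\theta\in(0,1)$ for which one of the following holds:

- $(X,(1-\theta)E)$ is not lc;
- $(K_X+(1-\theta)E)\cdot H^{n-1}>\theta H^n$.

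Let $\varepsilon_1$ be given by Corollary 4.4, and put $\varepsilon_0=\min(\theta,\varepsilon_1)$. An $\varepsilon$-cover with $\varepsilon<\varepsilon_0$ would have $\Delta_f\ge(1-\theta)E$. In either case this contradicts Lemma 2.3.

This proves Theorem A with a constant depending on $X$.

**Uniformity in the target.** Fano $n$-folds form a bounded family [KMM92]. In a smooth family of Fano manifolds the Picard number and the index are locally constant, and $\mathbb P^n$ is characterized by having index $n+1$. So our targets are the fibres of finitely many smooth projective families $\mathcal X\to T$.

By Noetherian induction, it suffices to find a common $\varepsilon_0$ over a dense open subset of an irreducible $T$. For this we may replace $T$ by any variety dominating it.

The geometric generic fibre is defined over a field abstractly isomorphic to $\mathbb C$, so the preceding constructions apply to it. The data that determine $\varepsilon_0$ are independent of the cover, and consist of finitely many varieties, maps, divisors and rational functions:

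- In the nonlinear case, they are the family of the spaces $\mathcal K_x$ over an open subset of the fibre, with its universal curve, evaluation map and tangent map.
- In the linear case, they are $V\to B$, the map $\mu$, the divisor $E$ with a log resolution, and, for each component of $E$, the objects chosen in Steps 1 and 2 of the proof of Proposition 4.2, together with the birational action of $G$.

After a generically finite base change, these data spread out over $T$. Their properties used in the proofs are constructible on $T$. These properties are geometric irreducibility, smoothness, properness, finiteness, dominance, degrees of maps, splitting types, identities between rational maps, orders along divisors, and the nonconstancy of $\bar\varphi$ on general fibres of $D\to D^*$. After shrinking $T$, they hold on every fibre.

After shrinking again, the numbers $e$ and $\lambda$, the degree and log canonical threshold of $E$, and the numbers listed in Remark 4.3 are constant. These numbers determine $\varepsilon_0$. So one value of $\varepsilon_0$ works on all fibres. ∎

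### Proof of Corollary B

A surjective endomorphism of $X$ is finite. If its degree is greater than one, its iterates have unbounded degree. Theorem A with $Y=X$ gives $X\cong\mathbb P^n$. ∎

### Proof of Corollary C

If $-K_X$ is ample, apply Theorem A. If $K_X$ is ample, the ramification formula gives $\deg f\le K_Y^n/K_X^n$.

Suppose that $K_X\equiv0$. We follow [ARV99]. First, $X$ is not a finite étale quotient of a complex torus. Indeed, a flat Kähler manifold of dimension at least two has reducible complex holonomy representation [Lu21], so it has $h^{1,1}\ge2$. By Yau's theorem, it follows that $c_2(X)\cdot H^{n-2}>0$ for a very ample $H$. We can therefore choose an integer $t\ge2$ such that
$$c_n(\Omega_X(tH))>t^nH^n .$$
Since $\Omega_X(tH)$ is globally generated, the inequality of [ARV99] gives
$$\deg f\cdot c_n(\Omega_X(tH))\le c_n(\Omega_Y(tf^*H)).$$
Write $f^*H\equiv mL$ with $L$ very ample on $Y$, and divide by $\deg f=m^nL^n/H^n$. The right side tends to $t^nH^n$ as $m\to\infty$. Hence $m$, and with it $\deg f$, is bounded in terms of the numbers $c_j(X)\cdot H^{n-j}$ and $c_j(Y)\cdot L^{n-j}$. ∎
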